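# The classification of simply connected 7-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify closed smooth simply connected 7-manifolds up to diffeomorphism, with no assumption on the second Stiefel–Whitney class or on torsion in homology. This extends Crowley and Nordström's classification of 2-connected 7-manifolds. An isomorphism of primary invariants is induced by a diffeomorphism exactly when two obstructions vanish. We describe the obstruction groups explicitly and determine which values of all the invariants occur.

## 1. Introduction

Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. Abelian groups are finitely generated. The letters $M$ and $M_i$ always denote closed simply connected 7-manifolds.

### 1.1. Background

Closed simply connected manifolds were classified in dimension 5 by Smale and Barden, and in dimension 6 by Wall [W2], Jupp [J] and Zhubr [Z]. In dimension 7, Crowley and Nordström [CN, Theorem 1.3] settled the case $H_2(M)=0$, completing work of Wilkens and Crowley [Cr].

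For torsion-free $H_2(M)$, Kreck [K2, Theorem 5] proved a diffeomorphism criterion which asks for a bordism with vanishing characteristic numbers. It extends earlier work of Kreck and Stolz [KS]. Converting it into invariants requires a computation in 8-dimensional bordism, which Kreck made for two families.

Little was known when $H_2(M)$ has torsion. Xu [X] recently studied manifolds with $H_3(M)=0$ and $H_2(M)$ of prime order, assuming that $M$ is not spin if the prime is 2. That paper records the classification of simply connected rational homology 7-spheres as an open problem.

Here we treat all closed simply connected 7-manifolds.

### 1.2. The classification

We write $\Gamma$ for Whitehead's quadratic functor [Wh], $\gamma\colon A\to\Gamma(A)$ for the universal quadratic map, and $[a,a']=\gamma(a+a')-\gamma(a)-\gamma(a')$. If $V$ is free, then $\Gamma(V)$ is the group of symmetric bilinear forms on $V^*$. The Pontryagin square is denoted by $\mathfrak P\colon H^{2k}(-;A)\to H^{4k}(-;\Gamma(A))$.

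Given an abelian group $H$ and a homomorphism $w\colon H\to\mathbb Z/2$, put $K=K(H,2)$. Let $B=B(H,w)$ be the homotopy pullback of $w\colon K\to K(\mathbb Z/2,2)$ and $w_2\colon BSO\to K(\mathbb Z/2,2)$. The group $A=H_4(B)$ and the Wu class $v=v_4\colon A\to\mathbb Z/2$ are
$$A=\{(k,g)\in\mathbb Z\oplus\Gamma(H): k\equiv\Gamma(w)g \bmod 2\},\qquad v(k,g)=\tfrac12\bigl(k+\Gamma(w)g\bigr),\tag{1.1}$$
where $\Gamma(w)$ takes values in $\Gamma(\mathbb Z/2)=\mathbb Z/4$. The element $a_*=(2,0)$ has $v(a_*)=1$.

Extending the terminology of [CN], we define the *base* of $M$ to consist of:

- the group $H=H_2(M)$ and the homomorphism $w=w_2(M)$;
- the image $\omega\in H_7(K)$ of the fundamental class;
- the group $G=H^4(M)$, with the linking form $b$ on its torsion subgroup;
- the element $u\in G\otimes\bar A$ defined in §2.1, where $\bar A=A/A_\omega$ and $A_\omega=\{(0,y\cap\omega):y\in H^3(K)\}$.

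The element $u$ records $p_1(M)$ and the products of 2-dimensional classes. The Wu class descends to $\bar A$.

An abstract *base* is a tuple $(H,w,\omega,G,b,u)$ in which $b$ is nonsingular and symmetric, $(1\otimes v)u=0$, and $\omega$ lies in the subgroup $\Omega(H,w)$ of Theorem 1.2 below. A base determines three subgroups of $\mathbb Z\oplus\Gamma(\bar A)$.

- The group $\mathcal L$ is generated by the elements $(1,\gamma(a))$ with $v(a)=1$.
- The group $\mathcal C$ is the image of the group $\mathcal C(H,w)$ of Theorem 1.3 below.
- The group $\mathcal I$ consists of the elements $(0,\iota(f,s))$. Here $f\in\operatorname{Hom}(G,\bar A)$, and $s\colon G\times G\to\mathbb Z$ is a symmetric form with $s(g,g)\equiv vf(g)$ mod 2. If $u=\sum g_i\otimes a_i$, then
$$\iota(f,s)=\sum_i[f(g_i),a_i]+\Gamma(f)\epsilon-\sum_i s(g_i,g_i)\gamma(a_i)-\sum_{i<j}s(g_i,g_j)[a_i,a_j].$$
The element $\epsilon\in\Gamma(G)$ is the image of $\lambda\in\Gamma(V^*)$, for any lattice $(V,\lambda)$ presenting $(G,b)$.

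We shall see that $\mathcal C+\mathcal I\subseteq\mathcal L$. Put
$$\mathcal K_1=\operatorname{Hom}(G,\mathbb Z/2)/v_*\operatorname{Hom}(G,\bar A),\qquad \mathcal K_2=\mathcal L/(\mathcal C+\mathcal I).$$
An isomorphism $\Phi$ from the base of $M_0$ to that of $M_1$ is a pair of isomorphisms, on $H_2$ and on $H^4$, preserving all the data. In §2.5 we associate to it an element $\delta_1(\Phi)\in\mathcal K_1$ and, when this vanishes, an element $\delta_2(\Phi)\in\mathcal K_2$. Both are computed from intersection forms of coboundaries, and both are additive under composition.

**Theorem 1.1 (Smooth classification).**

1. Every base is isomorphic to the base of a closed simply connected 7-manifold.
2. An isomorphism $\Phi$ from the base of $M_0$ to that of $M_1$ is induced by a diffeomorphism if and only if $\delta_1(\Phi)=0$ and $\delta_2(\Phi)=0$.
3. For fixed $M_0$, every element of $\mathcal K_i$ equals $\delta_i(\Phi)$ for some $M_1$ and $\Phi$, for $i=1,2$.

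Consequently the manifolds whose base is identified with a given base, up to diffeomorphisms respecting the identifications, are in bijection with $\mathcal K_1\times\mathcal K_2$.

### 1.3. Elaboration of the classification

Two bordism computations make Theorem 1.1 explicit. Write $H=F/R$ with $F$ free, and call $z\in F^*$ *characteristic* if it reduces to $w$ mod 2. A *cubic form* on a lattice is the diagonal of an integral symmetric trilinear form.

**Theorem 1.2.** The group $H_7(K)$ is the group of cubic forms $m(z;s)$ on $F^*\oplus R^*$ with $m(z;0)=m(z;z|_R)=0$, modulo the forms
$$d\theta(z;s)=\theta(z;z|_R,s)-\theta(z;s,s).$$
Here $\theta(z;s,t)$ ranges over the cubic forms on $F^*\oplus R^*\oplus R^*$ that vanish for $s=0$ and for $t=0$.

The map $\Omega_7(B)\to H_7(K)$ is injective. Its image $\Omega(H,w)$ consists of the classes of those $m$ with $m(z;2s)\equiv0$ mod 48 for all $s$ and all characteristic $z$.

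A $B$-manifold $X$ carries a tautological class $u_X\in H^4(X;A)$. If $X$ is closed of dimension 8, put
$$\chi(X)=\bigl(\sigma(X),\langle\mathfrak P(u_X),[X]\rangle\bigr)\in\mathbb Z\oplus\Gamma(A),$$
where $\sigma$ is the signature. Let $\mathcal C(H,w)=\chi(\Omega_8(B))$. To describe this group we name some elements of $A$:
$$\alpha(a)=(0,\gamma(a))\ \text{ if }w(a)=0,\qquad \rho(e)=(1,-\gamma(e))\ \text{ if }w(e)=1,\qquad a{\cdot}a'=(0,[a,a']).$$

**Theorem 1.3.**

1. If $H$ is free, then $\chi(X)$ amounts to $\sigma$, $P=p_1^2[X]$ and the integral symmetric multilinear forms $\pi(xy)=p_1xy[X]$ and $m(xyzt)=xyzt[X]$ on $H^*$. Such data occur if and only if, for every characteristic $c\in H^*$,
$$\frac{m(c^4)}{384}-\frac{\pi(c^2)}{192}+\frac{P-4\sigma}{896}\in\mathbb Z.\tag{1.2}$$
2. In general, $\mathcal C(H,w)$ is generated by the image of $\mathcal C(F,w)$ and the following elements, where $2a=2a'=2e=0$, $w(a)=w(a')=0$ and $w(e)=1$:
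   - (a) $\bigl(1,\gamma(a_*+\alpha(a))\bigr)$;
   - (b) $\bigl(0,[\rho(e)+e{\cdot}a,\ e{\cdot}a]\bigr)$;
   - (c) $\bigl(0,[e{\cdot}a,\alpha(a')]+[e{\cdot}a'+a{\cdot}a',\ a{\cdot}a']\bigr)$.

### 1.4. Inertia and examples

Let $\Sigma$ be the boundary of the $E_8$-plumbing, a generator of $\Theta_7\cong\mathbb Z/28$.

**Corollary 1.4.** There is a diffeomorphism $M\to M\sharp k\Sigma$ inducing the identity on homology if and only if $(8k,0)\in\mathcal C+\mathcal I$. An isomorphism of bases $\Phi$ is induced by a diffeomorphism $M_0\sharp k\Sigma\to M_1$ for some $k$ if and only if $\delta_1(\Phi)=0$ and $\delta_2(\Phi)$ is a multiple of $(8,0)$.

**Corollary 1.5.** For $n\ge1$ there are exactly $28\gcd(n,24)$ diffeomorphism classes of spin $M$ with $H_2(M)\cong\mathbb Z/n$ and $H_3(M)=0$.

For primes $n\geq5$ this agrees with [X, Theorem 1.2]. For $n=3$ we find 84 classes where 28 are stated there. Remark 5.1 exhibits the additional invariant directly.

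We do not treat homeomorphisms. Nor do we give a general formula for the action of automorphisms of the base on $\mathcal K_1\times\mathcal K_2$, which would determine the full inertia group.

### 1.5. An overview of the proof

As in [CN], we present $M$ as the boundary of a form. Since $M$ need not bound over $B$, we work relative to a *core*, a bordant manifold with $H_3=0$. Passing to $\bar A$ then removes the torsion in $H_4$.

Gluing forms along their boundaries is an idea of Wall [W4], developed in [Cr]. The final surgery step is Kreck's [K1, Theorem 3]. Forms with a linear map to $H_4(B)$ are the Q-forms used by Nagy [N] in even dimensions. Their Witt groups were computed by Crowley and Nagy [CNa], and the first step in the proof of Lemma 2.2 reproves the part of their result that we need. For the bordism computations we use a simplicial resolution of $H$, in the manner of Dold and Puppe [DP].

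### 1.6. Organisation

Section 2 defines the invariants and Section 3 proves Theorem 1.1. Section 4, which uses only §2.1, proves Theorems 1.2 and 1.3. Section 5 contains examples.

## 2. Invariants

### 2.1. Basic invariants

The space $B$ is simply connected, with $\pi_2(B)=H$ and $\pi_3(B)=0$. Since $H_3(K)=0$ and $H_4(K)=\Gamma(H)$, the fibration $BSpin\to B\to K$ gives $H_3(B)=0$ and an exact sequence $\mathbb Z\to H_4(B)\to\Gamma(H)\to0$. The class $p_1$ has the value $\pm2$ on the generator of $\mathbb Z$, and $p_1\equiv w_2^2$ mod 2. This gives the description of $A$ in (1.1), with first coordinate $p_1$. The formula for $v$ follows from $v_4=w_4+w_2^2$ and Wu's relation $\mathfrak P(w_2)\equiv p_1+2w_4$ mod 4.

The identity of $A$ is an element of $H^4(B;A)$, and $u_X$ is its pullback.

Call a $B$-manifold *marked* if it is simply connected and its second homology maps isomorphically to $H$. An isomorphism $H_2(M)\cong H$ preserving $w$ determines a unique marked structure on $M$, because $H^1(M;\mathbb Z/2)=0$. Any $B$-manifold of dimension $n$ can be changed by interior surgeries so that its map to $B$ is $[n/2]$-connected [K1, Proposition 4].

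For marked $M$, the group $H^3(K)=\operatorname{Ext}(H,\mathbb Z)$ is the torsion subgroup of $H^3(M)$. By duality, the torsion subgroup $TH_4(M)$ maps onto $A_\omega\subset A$. Since $v_4(M)=0$, the map $v$ descends to $\bar A$. For any finite complex $X$ there is an exact sequence
$$0\to H^4(X)\otimes\bar A\to H^4(X;\bar A)\to\operatorname{Hom}(TH_4(X),\bar A)\to0.\tag{2.1}$$
So the reduction of $u_M$ is an element $u\in G\otimes\bar A$, and $(1\otimes v)u=0$.

From now until the end of Section 3 we fix $H$, $w$ and $\omega\in\Omega(H,w)$.

### 2.2. Characteristic forms

A *form* $V=(V,\lambda,\mu)$ is a free abelian group with a symmetric bilinear form $\lambda$ and a homomorphism $\mu\colon V\to\bar A$. It is *characteristic* if $\lambda(x,x)\equiv v\mu(x)$ mod 2 for all $x$. We write $\hat\lambda\colon V\to V^*$ for the adjoint, and $\mathbb H$ for the hyperbolic plane with $\mu=0$.

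The *boundary* of $V$ is $(G,b,u)$, where $G=\operatorname{coker}\hat\lambda$, the linking form $b$ is induced by $-\lambda^{-1}$, and $u$ is the image of $\mu\in V^*\otimes\bar A$.

**Lemma 2.1.** If $(1\otimes v)u=0$, then $(G,b,u)$ is the boundary of a characteristic form.

*Proof.* By [W1, Theorem 6], every linking form is presented by an even nondegenerate lattice. Adding a zero form gives an even lattice $(V,\lambda)$ presenting $(G,b)$. Lift $u$ to $\mu\in V^*\otimes\bar A$. Then $v\mu\equiv\hat\lambda(y)$ mod 2 for some $y\in V$. Replace $\mu$ by $\mu-\hat\lambda(y)\otimes a_*$. ∎

If $V$ is nonsingular, regard $\lambda^{-1}$ as an element of $\Gamma(V)$ and put
$$\chi(V)=\bigl(\sigma(\lambda),\Gamma(\mu)\lambda^{-1}\bigr)\in\mathbb Z\oplus\Gamma(\bar A).$$
Suppose that $\lambda$ and $\mu$ vanish on a direct summand $D$. Then $V\cong(D^\perp/D)\oplus E$, where $D$ has half rank in $E$. The inverse form of $E$ maps to zero in $\Gamma(E/D)$, so $\chi(D^\perp/D)=\chi(V)$.

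The values of $\chi$ on nonsingular characteristic forms make up exactly $\mathcal L$. Indeed, adding $\langle1\rangle\oplus\langle-1\rangle$, with $\mu=a_*$ on both generators, makes the form odd and indefinite, hence diagonalisable.

A *lagrangian* is a subgroup $L$ with $L=L^\perp$ and $\mu(L)=0$.

**Lemma 2.2.** Let $V$ be nonsingular and characteristic with $\chi(V)=0$. Let $\partial\colon V\to G$ be a surjection with $\mu(\ker\partial)=\bar A$, extended by zero over added copies of $\mathbb H$. Then for some $k$ the form $V\oplus\mathbb H^k$ has a lagrangian $L$ with $\partial L=G$.

*Proof. Step 1: finding a lagrangian.* Write $\bar A=A_0/A_1$ with $A_0$ free. Lift $\mu$ to $\tilde\mu\colon V\to A_0$, and put $\tilde\gamma=\Gamma(\tilde\mu)\lambda^{-1}$.

For $r\in A_1$ and $a\in A_0$, let $E(r,a)$ have a basis $e,f$ with
$$\lambda(e,e)=0,\quad\lambda(e,f)=1,\quad\lambda(f,f)=v(a)\in\{0,1\},\quad\tilde\mu(e)=r,\quad\tilde\mu(f)=a.$$
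As forms over $\bar A$ we have $V\oplus\pm E(r,a)\cong V\oplus\mathbb H$. To see this, choose $x\in V$ with $\mu(x)=-\mu(f)$. Then $e$ and $f+x$ span a copy of $\mathbb H$, whose complement is isomorphic to $e^\perp/e\cong V$. So we may add these planes freely. Each changes $\tilde\gamma$ by $\pm([r,a]-v(a)\gamma(r))$.

The kernel of $\Gamma(A_0)\to\Gamma(\bar A)$ is generated by the elements $\gamma(r)$ and $[r,a]$. Modulo the changes just described, $\gamma$ is additive on $A_1$ and $[r,a]=v(a)\gamma(r)$. We may therefore assume that $\tilde\gamma=\gamma(r)$ for a single $r\in A_1$.

Let $c\in A_0^*$ lift $v$. Then $c(r)$ is even, and $c\tilde\mu$ is a characteristic covector of $\lambda$. Hence $y(r)^2\equiv y(r)c(r)\equiv0$ mod 2 for all $y\in A_0^*$, so $r=2a$ for some $a\in A_0$. By van der Blij's lemma, $4c(a)^2\equiv\sigma=0$ mod 8, so $v(a)=0$. Now $\gamma(r)=[r,a]$, and one more plane makes $\tilde\gamma=0$.

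Adding planes $E(0,a)$, we also make $\tilde\mu$ onto. Then $I=\hat\lambda^{-1}\tilde\mu^*(A_0^*)$ is an isotropic summand with $I^\perp=\ker\tilde\mu$. The lattice $I^\perp/I$ is even and unimodular of signature zero, so it is hyperbolic. The preimage of one of its lagrangians is a lagrangian of $V$.

*Step 2: enlarging $\partial L$.* Let $L\subset V$ be a lagrangian and let $g\in G$. Choose $x\in\ker\mu$ with $\partial x=g$. Let $e,f$ be the standard basis of $\mathbb H$, and put $x'=x+e-\frac12\lambda(x,x)f\in V\oplus\mathbb H$. Then $x'$ and $f$ span a copy of $\mathbb H$. The map $y\mapsto y-\lambda(y,x)f$ identifies $V$ with its complement and preserves $\partial$. Thus $x'$ and the image of $L$ span a lagrangian whose image in $G$ is $\partial L+\mathbb Zg$. Repeat for a set of generators of $G$. ∎

### 2.3. Gluing forms

Let $V_0$ and $V_1$ be characteristic forms, and let $\phi\colon G_0\to G_1$ be an isomorphism of their boundaries. A *gluing along $\phi$* is a nonsingular form $(V,\lambda,\mu)$, not necessarily characteristic, with two properties:

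- it contains $(V_0,-\lambda_0,\mu_0)$ and $(V_1,\lambda_1,\mu_1)$, each as the orthogonal complement of the other;
- the maps $\partial_i\colon V\cong V^*\to V_i^*\to G_i$ satisfy $\phi\partial_0=\partial_1$.

We identify $G_0=G_1=G$ and $\partial_0=\partial_1=\partial$. The map $V\to V_i^*$ is onto with kernel $V_{1-i}$. So $\partial$ is onto with kernel $S=V_0+V_1$, and $V$ maps onto the fibre product $Q=V_0^*\times_GV_1^*$.

The homomorphism $x\mapsto\lambda(x,x)-v\mu(x)$ mod 2 vanishes on $S$. It defines the *defect* $q_V\in\operatorname{Hom}(G,\mathbb Z/2)$, which is zero exactly when $V$ is characteristic.

**Lemma 2.3.** Gluings along $\phi$ exist. If $(V,\lambda,\mu)$ is one, then up to isomorphism the others are exactly the forms
$$(V,\ \lambda+\partial^*s,\ \mu+f\partial),$$
where $s$ is an integral symmetric form on $G$ and $f\in\operatorname{Hom}(G,\bar A)$. This modification adds $g\mapsto s(g,g)-vf(g)$ to the defect and adds $(0,\iota(f,s))$ to $\chi$.

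*Proof. Existence.* A complement to the radical of $V_i$ splits $G_i$ into its torsion subgroup and a free summand. Every splitting of $G_i$ arises in this way, so we may choose splittings preserved by $\phi$. It is then enough to glue the underlying lattices in two cases.

If the $\lambda_i$ are zero, use the hyperbolic form on $G^*\oplus G$. If they are nondegenerate, use $Q$ with the form $-\lambda_0^{-1}\oplus\lambda_1^{-1}$, embedding $V_0$ by $-\hat\lambda_0$ and $V_1$ by $\hat\lambda_1$. This form is integral because $\phi$ preserves $b$, and it is unimodular by comparison of determinants.

The sequence $V^*\to V_0^*\oplus V_1^*\to G\to0$ is exact, and remains so after tensoring with $\bar A$. Since $\phi$ preserves $u$, the pair $(\mu_0,\mu_1)$ extends over $V$.

*Comparison.* Define $j\colon G^*\to V$ by $\lambda(j\eta,x)=\eta(\partial x)$. Its image is $V_0\cap V_1$, which is the radical of both $V_0$ and $V_1$. It follows that the group $S$ and its pairing with $Q$ do not depend on the gluing. Since $V$ is unimodular, the saturation $S'$ of $S$ in $V$ consists of the elements of $S\otimes\mathbb Q$ that pair integrally with $Q$. So $S'$ does not depend on the gluing either.

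Choose elements of $Q$ representing a basis of $G$ modulo torsion, and lift them to each of two gluings. The lifts span complements to $S'$, and so identify the two groups compatibly with $S'$ and $Q$. The two bilinear forms then agree when one argument lies in $S'$, and the two maps to $\bar A$ agree on $S$. Their differences are therefore of the form $\partial^*s$ and $f\partial$.

Conversely, since $\partial j=0$, the form $\lambda+\partial^*s$ has inverse $\lambda^{-1}-\Gamma(j)s$. It has the same signature as $\lambda$, and $V_0$ and $V_1$ remain orthogonal complements.

*The invariants.* The formula for the defect is immediate. The new second component of $\chi$ is
$$\Gamma(\mu+f\partial)\lambda^{-1}-\Gamma(\mu j)s.$$
Expand the first term using $\gamma(a+a')=\gamma(a)+\gamma(a')+[a,a']$. We have $(\partial\otimes\mu)\lambda^{-1}=u$ and $\mu j(\eta)=(\eta\otimes1)u$. Also $\Gamma(\partial)\lambda^{-1}$ is the image $\epsilon$ of $\lambda_1$ in $\Gamma(G)$. The change is thus $\iota(f,s)$. ∎

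The element $\Gamma(\partial)\lambda^{-1}$ is also the image of $-\lambda_0$. Gluing a lattice first to itself and then to another presentation shows that $2\epsilon=0$ and that $\epsilon$ depends only on $(G,b)$. Moreover $\epsilon$ maps to zero in $G\otimes G$. Hence $\iota$ is additive, and $\mathcal I$ is a subgroup.

**Lemma 2.4.** Let $V$ glue $V_0$ to $V_1$ along $\phi$, and let $V'$ glue $V_1$ to $V_2$ along $\phi'$. Then there is a gluing of $V_0$ to $V_2$ along $\phi'\phi$ with defect $q_V+q_{V'}$ and invariant $\chi(V)+\chi(V')$.

*Proof.* Both $\lambda$ and $\mu$ vanish on the summand $D=\{(y,-y):y\in V_1\}$ of $V\oplus V'$. The group $D^\perp$ consists of the pairs $(x,x')$ with the same image in $V_1^*$. The nonsingular form $D^\perp/D$ contains $V_0$ and $V_2$.

If $(x,x')\in D^\perp$ is orthogonal to $V_0$, then $x\in V_1$. Modulo $D$ we may take $x=0$, and then $x'\in V_2$. By symmetry, $V_0$ and $V_2$ are each other's complements. The assertions about $\partial$, the defect and $\chi$ follow from the description of $D^\perp$ and §2.2. ∎

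### 2.4. Cores and coboundaries

A *core* is a closed marked 7-manifold $N$ with class $\omega$ and $H_3(N)=0$.

**Lemma 2.5.** Cores exist.

*Proof.* Start with a marked $M$ representing $\omega$. Every class in $H_3(M)$ is represented by an embedded sphere with trivial normal bundle. The fibre of $B\to BSO$ has no homotopy above degree 2, so the $B$-structure extends over a 4-handle attached with any framing. The resulting surgery preserves the marking. Surgery on a primitive class replaces $H_3(M)$ by its quotient by that class [KM, §5]. So we may assume that $H_3(M)$ is finite.

Attach 4-handles along generators $g_i$ of $H_3(M)$. Let $Z$ be the trace and $N$ its other end. Then $H_3(Z)=0$, and $H_4(Z,M)$ carries a rational intersection form $\Lambda$. Modulo $\mathbb Z$, its matrix is the linking matrix of the $g_i$, up to an overall sign. Changing linking numbers and framings adds any integral symmetric matrix.

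By [W1, Theorem 6], we can therefore choose the $g_i$ and the handles so that $(H_4(Z,M),\Lambda)=(V^*,\lambda^{-1})$ for a nondegenerate lattice $(V,\lambda)$, with $H_3(M)=V^*/\hat\lambda V$. The image of $H_4(Z)$ in $V^*$ is $\hat\lambda V$. The form $\Lambda$ maps this isomorphically onto $H_4(Z,N)=V^{**}$. Hence $H_3(N)=0$. ∎

A *coboundary of $M$ relative to $N$* is a marked $B$-bordism $W$ with $\partial W=M\sqcup-N$ and $H_3(W)=0$. By Theorem 1.2 and surgery, every marked $M$ with class $\omega$ has one.

The groups $H_k(W,N)$ and $H_k(W,M)$ vanish for $k\le3$. By duality, they are free for $k=4$ and vanish for $k>4$. The group $H_4(N)\cong\operatorname{Ext}(H,\mathbb Z)$ is finite, so it is the torsion subgroup of $H_4(W)$. Thus
$$V_W=H_4(W,N)=H_4(W)/H_4(N)$$
is a characteristic form, with $\lambda$ the intersection form and $\mu$ induced by $W\to B$. We have $H^4(W)=V_W^*$ and $H^4(W,M)\cong V_W$. The cohomology sequence of $(W,M)$ and the usual formula for the linking form [CN, §2.1] identify the boundary of $V_W$ with $(H^4(M),b,u)$.

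If $Z$ is a coboundary of $N$ relative to another core, then $V_Z$ is nonsingular. In that case $V_{Z\cup W}=V_Z\oplus V_W$, by the Mayer–Vietoris sequence.

**Lemma 2.6.** For every core $N$, every characteristic form is isomorphic to $V_W$ for some coboundary $W$ relative to $N$.

*Proof.* The pair $(B,N)$ is 3-connected, so $\pi_4(B,N)=H_4(B,N)=\bar A$. Represent the values of $\mu$ on a basis by disjoint embedded 3-spheres in $N$, with null-homotopies in $B$. Attaching 4-handles with compatible framings gives a coboundary with the required $\mu$.

Its intersection form differs from the required one by an even form, since both are characteristic. As in Wall's realisation theorem [W3, Theorem 5.8], moving the attaching link by a regular homotopy with prescribed double points adds any even form. This does not change $\mu$. ∎

**Lemma 2.7.**

1. As $Z$ ranges over the coboundaries of $N$ relative to itself, $\chi(V_Z)$ ranges over $\mathcal C$. Every value occurs with $Z\to B$ 4-connected.
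2. Let $W_i$ be coboundaries of $M_i$ relative to $N$. If $f\colon M_0\to M_1$ is a diffeomorphism preserving the markings, then there is a characteristic gluing $V$ of $V_{W_0}$ to $V_{W_1}$ along $(f^*)^{-1}$ with $\chi(V)\in\mathcal C$.

*Proof.* (1) Identify the two ends of $Z$ to obtain a closed $B$-manifold $X$. Since $H_3(N)=0$, the torsion of $H_4(X)$ is the image of $H_4(N)$, and the torsion-free quotient is $V_Z$. By (2.1), the reduction of $u_X$ has the form $\sum y_i\otimes a_i$ with the $y_i$ integral. Its Pontryagin square is $\sum y_i^2\gamma(a_i)+\sum_{i<j}y_iy_j[a_i,a_j]$. So $\chi(X)$ reduces to $\chi(V_Z)$.

Conversely, given a closed $X$, obtain $Z$ by surgery on $(N\times I)\sqcup X$. Identifying its ends gives a manifold bordant to $(N\times S^1)\sqcup X$, and $\chi(N\times S^1)=0$.

(2) Take $V=V_Z$ with $Z=(-W_0)\cup_fW_1$. The exact sequence
$$0\to H_4(W_1,N)\to H_4(Z,N)\to H_4(W_0,M_0)=V_{W_0}^*$$
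shows that $V_{W_1}=V_{W_0}^\perp$, and the reverse equality holds by symmetry. Under $V\cong H^4(Z)$, the map $\partial_i$ is restriction to $M_i$. Now apply (1). ∎

### 2.5. The obstructions

Let $\Phi$ be an isomorphism from the base of $M_0$ to that of $M_1$. Use its first component to mark both manifolds over $B$, and write $\phi$ for its second component. Choose a core $N$ and coboundaries $W_i$ of $M_i$ relative to $N$. Choose a gluing $V$ of $V_{W_0}$ to $V_{W_1}$ along $\phi$.

**Definition 2.8.** Put $\delta_1(\Phi)=[q_V]\in\mathcal K_1$. If this vanishes, use Lemma 2.3 to choose $V$ characteristic, and put $\delta_2(\Phi)=[\chi(V)]\in\mathcal K_2$.

Lemma 2.7(1) gives $\mathcal C\subseteq\mathcal L$. Applying Lemma 2.3 to a characteristic self-gluing, which exists by Lemma 2.7(2), gives $\mathcal I\subseteq\mathcal L$.

**Proposition 2.9.** The elements $\delta_1(\Phi)$ and $\delta_2(\Phi)$ do not depend on the choices. They are additive under composition, and they vanish if $\Phi$ is induced by a diffeomorphism.

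*Proof.* A homomorphism $g\mapsto s(g,g)$ mod 2 factors through a free group, so it lies in $v_*\operatorname{Hom}(G,\bar A)$. Independence of $V$ therefore follows from Lemma 2.3.

To change $W_i$, apply Lemma 2.7(2) to the identity of $M_i$ and compose gluings by Lemma 2.4. To change $N$, replace both $W_i$ by $Z\cup W_i$, where $Z$ is a coboundary of $N$ relative to the new core. This replaces $V$ by $V\oplus V_Z\oplus-V_Z$, which has the same defect and the same $\chi$.

The remaining assertions are Lemmas 2.4 and 2.7(2). ∎

## 3. The classification of simply connected 7-manifolds

### 3.1. Constructing diffeomorphisms

**Proposition 3.1.** If $\delta_1(\Phi)=0$ and $\delta_2(\Phi)=0$, then $\Phi$ is induced by a diffeomorphism.

*Proof.* Write $V_i=V_{W_i}$. By Lemma 2.3 there is a characteristic gluing $V$ with $\chi(V)\in\mathcal C$. Replace $W_1$ by $Z\cup W_1$, with $Z$ as in Lemma 2.7(1). We can then assume that $\chi(V)=0$ and that $W_1\to B$ is 4-connected, so that $\mu(V_1)=\bar A$. After connected sums of $W_1$ with copies of $S^4\times S^4$, Lemma 2.2 provides a lagrangian $L\subset V$ with
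$$L+V_0+V_1=V.\tag{3.1}$$

Let $W=(-W_0)\cup_NW_1$. This is a bordism from $M_0$ to $M_1$, and $W\to B$ is 4-connected. The torsion of $H_4(W)$ is the image of $H_4(N)$, and the quotient is $V_0\oplus V_1$. The relative homology groups are concentrated in degree 4, where
$$H_4(W,M_0)\cong V_0^*\oplus V_1,\qquad H_4(W,M_1)\cong V_0\oplus V_1^*.$$
Up to signs, the maps to these groups from $V_0\oplus V_1$ are $\hat\lambda_0\oplus1$ and $1\oplus\hat\lambda_1$. Define
$$U=\{(y_0,y_1)\in V_0\oplus V_1:y_0+y_1\in L\}.$$
The intersection form and $\mu$ vanish on $U$. The kernel of $V_0\oplus V_1\to V$ has rank $\operatorname{rk}G$, and $L/(L\cap S)\cong G$ by (3.1). So $\operatorname{rk}U=\operatorname{rk}L$, which is half the rank of $H_4(W,M_i)$.

We claim that $U\to H_4(W,M_0)$ is split injective. It suffices to prove injectivity modulo each prime $p$. Suppose that $(y_0,y_1)\in U$, with $\hat\lambda_0y_0\in pV_0^*$ and $y_1\in pV_1$. Then $y_0$ pairs trivially mod $p$ with $V_0$ and with $V_1$. It also pairs trivially mod $p$ with $L$, because $y_0+y_1\in L$. By (3.1) and unimodularity, $y_0\in pV$. Since $V_0$ and $L$ are summands, $(y_0,y_1)\in pU$. This proves the claim, and the same argument applies to $M_1$.

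Since $H_4(N)$ maps onto $A_\omega$, a basis of $U$ lifts to the kernel of $H_4(W)\to H_4(B)$. By the relative Hurewicz theorem, the lifts are represented by spheres that are null-homotopic in $B$. The Whitney trick makes these spheres embedded and disjoint. Their normal bundles are stably trivial with Euler number zero, hence trivial. Let $W'$ be the result of surgery on them. It is simply connected.

Let $W^\circ\subset W$ be the complement of tubular neighbourhoods of the spheres. Intersection with the spheres maps $H_4(W,M_0)$ onto $U^*$, because $U$ is a summand of the dual group $H_4(W,M_1)$. The kernel contains $U$, and so equals $U$ by rank. Therefore $H_k(W^\circ,M_0)=0$ for $k\le3$, and $H_4(W^\circ,M_0)=U$. The 5-cells added by the surgery kill this group. The same holds for $M_1$, so by duality $W'$ is an h-cobordism. It gives a diffeomorphism $f\colon M_0\to M_1$. This preserves the markings, since the surgeries do not affect $H_2$.

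Finally, given $g\in G_0$, choose $x\in L$ with $\partial_0x=g$. The functional $\lambda(x,-)$ defines a class in $H^4(W)=V_0^*\oplus V_1^*$ that restricts to $g$ on $M_0$ and to $\phi(g)$ on $M_1$. It vanishes on $U$, so it extends over the trace of the surgeries. Hence $W'$ carries a class with the same boundary values, and $f^*\phi(g)=g$. ∎

### 3.2. The proof of the classification theorem

*Proof of Theorem 1.1.* Part (1) follows from Lemmas 2.1, 2.5 and 2.6. Part (2) follows from Propositions 2.9 and 3.1.

For (3), let $V_0=V_{W_0}$. Let $V$ be a characteristic gluing of $V_0$ to a second copy $V_1$ along the identity, with $\chi(V)\in\mathcal C$. If $E$ is nonsingular and characteristic, then $V\oplus E$ glues $V_0$ to $V_1\oplus E$. Realising $V_1\oplus E$ by Lemma 2.6 gives $\delta_1=0$ and $\delta_2=[\chi(E)]$. Every element of $\mathcal K_2$ arises in this way.

Any $q\in\operatorname{Hom}(G,\mathbb Z/2)$ is induced by evaluation at some $y\in V_1$ with $\hat\lambda_1y\in2V_1^*$. Add $x\mapsto\lambda(x,y)a_*$ to $\mu$. This leaves $V_0$ unchanged and replaces $V_1$ by another characteristic form with the same boundary. The new gluing has defect $q$. Applying Lemma 2.6 again realises $\delta_1=[q]$.

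For the last assertion, $\delta_1$ partitions the manifolds in question into nonempty sets indexed by $\mathcal K_1$. By additivity and parts (2) and (3), $\delta_2$ identifies each of these sets with $\mathcal K_2$ once one of its members is chosen. ∎

*Proof of Corollary 1.4.* Connected sum with $\Sigma$ adds the $E_8$-form, with $\mu=0$, to the form of a coboundary. It therefore fixes $\delta_1$ and changes $\delta_2$ by $(8,0)$. By duality, a diffeomorphism acts trivially on homology exactly when it acts trivially on $H_2$ and $H^4$. Now apply Theorem 1.1. ∎

## 4. Bordism groups

We use the James spectral sequence $H_p(K;\Omega_q^{Spin})\Rightarrow\Omega_{p+q}(B)$. Its differentials $d_2$ from rows 0 and 1 are dual to $Sq^2_w=Sq^2+w\cup{-}$, after reduction mod 2 in row 0 [Te].

### 4.1. The torsion-free case

Suppose that $H$ is free. Then $H^*(K;\mathbb Z/2)$ is a polynomial ring. As a complex under $Sq^2_w$, it is a tensor product of complexes $\mathbb Z/2[x]$ with differential $x^k\mapsto kx^{k+1}$ or $x^k\mapsto(k+1)x^{k+1}$. So it is exact in positive degrees. Consequently
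$$\Omega_3(B)=\Omega_5(B)=\Omega_7(B)=0,\tag{4.1}$$
and a class in $H_8(K)$ comes from $\Omega_8(B)$ exactly when it annihilates $Sq^2_wH^6(K;\mathbb Z/2)$.

By the classification of Wall [W2] and Jupp [J], the cup form $m$ and the linear form $\pi=p_1$ on $H^*$ give an isomorphism
$$\Omega_6(B)\cong\{(m,\pi):m(c)\equiv\pi(c)\bmod48\text{ for all characteristic }c\}.\tag{4.2}$$
For injectivity, note that a marked 6-manifold with $m=\pi=0$ is a connected sum of copies of $S^3\times S^3$ and linear $S^4$-bundles over $S^2$. It therefore bounds over $B$.

*Proof of Theorem 1.3(1).* The first assertion holds because $A$ is free and $A^*\otimes\mathbb Q$ is spanned by $p_1$ and the products $xy$. The expression (1.2) is $\langle e^{c/2}\hat A(X),[X]\rangle$, the index of a spin$^c$ Dirac operator, so the condition is necessary.

Conversely, suppose that (1.2) holds. Its third difference in the directions $2x,2y,2z$ shows that $m(xyz(c+x+y+z))$ is even. This says that $m$ annihilates $Sq^2_w(xyz)$. After subtracting a manifold we may thus assume that $m=0$.

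Comparing $c$ with $c+2x$ now gives $\pi(x^2+cx)\equiv0$ mod 48. Replacing $c$ by $c+2y$ gives $\pi(xy)\equiv0$ mod 24. So $\pi=24\pi'$, where $\pi'\in\Gamma(H)$ is even on every $x^2+cx$. Such $\pi'$ are generated by the elements $\gamma(e)$ with $w(e)=1$ and $[a,a']$ with $w(a)=w(a')=0$, as one checks in a basis with $w$ nonzero on at most one vector. Both kinds occur with $m=0$:

- For $24[a,a']$, take $S^2\times Y$, where $Y$ is a spin 6-manifold with $y^3=0$ and $p_1y=24$, supplied by (4.2). Map it to $K$ by $x\otimes a+y\otimes a'$, with $x$ a generator of $H^2(S^2)$.
- For $24\gamma(e)$, let $X_k$ be $\mathbb{CP}^2\times\mathbb{CP}^2$ with the class $z\otimes e$, where $z=kh_1+h_2$ and $h_1,h_2$ are the standard generators. Then $9X_1-X_3$ has $z^4=0$ and $p_1z^2=24$.

We may therefore assume that $m=\pi=0$. The remaining condition is $P\equiv4\sigma$ mod 896. All such pairs occur, since $(\sigma,\hat A)\colon\Omega_8^{Spin}\to\mathbb Z^2$ is onto. ∎

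### 4.2. A resolution

Now let $H=F/R$ be arbitrary. The groups $F_k=F\oplus R^k$ form a simplicial group, the nerve of the translation action of $R$ on $F$. It resolves $H$. Hence $K$ and $B$ are the realisations of $K(F_\bullet,2)$ and $B(F_\bullet,w)$.

The skeletal filtration gives a spectral sequence converging to $\Omega_*(B)$. Its $E^1$-term is the normalised complex $N_k\Omega_q$ of the simplicial group $\Omega_q(B(F_\bullet,w))$. The group $N_k\Omega_q$ is the summand corresponding to $B(F,w)_+\wedge K(R,2)^{\wedge k}$, so it vanishes for $q<2k$. It also vanishes for $q=3,5,7$, by (4.1). There is a similar spectral sequence for $H_*(K)$.

Write $N_k=N_kH_6$. This is the group of cubic forms in $(z;s_1,\dots,s_k)\in F^*\oplus(R^*)^k$ that vanish whenever some $s_i$ is zero. The differential $N_2\to N_1$ is the map $d$ of Theorem 1.2, and $N_1\to N_0$ sends $m$ to $m(z;z|_R)$. The vanishing just noted gives
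$$\Omega_7(B)=H_1(N_*\Omega_6),\qquad H_7(K)=H_1(N_*),\tag{4.3}$$
$$\Omega_8(B)/\operatorname{im}\Omega_8(B(F,w))=H_2(N_*\Omega_6),\qquad H_8(K)/\operatorname{im}H_8(K(F,2))=H_2(N_*).\tag{4.4}$$

We describe $N_k\Omega_6$ by (4.2). The linear form $\pi$ vanishes for $k\ge2$. It also vanishes on 1-cycles, because $R\to F$ is injective. A cubic form has coefficients divisible by 3 on monomials $x^2y$, and by 6 on monomials $xyz$ in distinct variables. It follows that $N_3\Omega_6=N_3$. It also follows that, for $\theta\in N_2$ and characteristic $z$,
$$\psi_\theta(s,t)=\tfrac1{24}\,\theta(z;2s,2t)\bmod2$$
is a bilinear form on $R^*$ that does not depend on $z$. We have $\theta\in N_2\Omega_6$ exactly when $\psi_\theta=0$.

For the rest of this section, write $H=\bigoplus C_i$, with each $C_i$ cyclic of infinite or prime power order $n_i$. We may assume that $w$ vanishes on $C_i$ for $i\ne0$: choose a summand of least order on which $w$ is nonzero, and add its generator to those of the other such summands. Use the corresponding presentation, so that $z|_R$ has coordinates $\zeta_i=n_iz_i$ for the finite $C_i$.

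### 4.3. Dimension 7

*Proof of Theorem 1.2.* The descriptions of $H_7(K)$ and of the image follow from (4.2) and (4.3), for any presentation. For injectivity, let $\theta\in N_2$ be such that $d\theta\in N_1\Omega_6$. It suffices to find a cycle in $N_2$ with the same form $\psi=\psi_\theta$. Subtracting it from $\theta$ then gives an element of $N_2\Omega_6$ with the same boundary.

The hypothesis says that $\psi(\zeta/2,s)=\psi(s,s)$ for all $s$ and all characteristic $z$. In particular $\psi(s,s)$ is linear in $s$, so $\psi$ is symmetric. For odd $n_i$, the coordinate $\zeta_i/2$ takes both parities, so the $i$th row of $\psi$ vanishes. For even $n_i$ we have $\zeta_i/2\equiv\varepsilon_i$ mod 2, where $\varepsilon_i=0$, except that $\varepsilon_0=1$ when $w\ne0$ and $n_0=2$. Thus $\psi_{ii}=\varepsilon_0\psi_{0i}$ for all $i$.

For even $n_i$ and $n_j$, define
$$\theta_{ij}=3\bigl(s_i^2t_j-s_jt_i^2-\zeta_is_it_j+\zeta_is_jt_i-\zeta_js_it_i\bigr)\in N_2.$$
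Substituting $s=\zeta$ or $s=t$ gives $-3\zeta_jt_i^2$ in both cases, so $\theta_{ij}$ is a cycle. Its bilinear form is
$$(1+\varepsilon_i)(s_it_j+s_jt_i)+\varepsilon_js_it_i.$$
These forms span the symmetric forms supported on the indices with $n_i$ even and satisfying $\psi_{ii}=\varepsilon_0\psi_{0i}$. ∎

### 4.4. Dimension 8

For a closed 8-dimensional $B$-manifold $X$, let $x_i\in H^2(X;C_i)$ be the components of its map to $K$. For finite $C_i$, let $\beta_i\in H^3(X)$ be the Bockstein of $x_i$. We omit evaluation on $[X]$ from the notation, and define
$$\nu_{ij}=\beta_i\,Sq^2\beta_j\in\mathbb Z/2,\qquad t_{ijk}=x_i\beta_j\beta_k\in\mathbb Z/n_i.$$
The number $\nu_{ij}$ is defined for $n_i$ and $n_j$ even. There is one number $t_{ijk}$ for each set of three finite summands belonging to the same prime. We order such a set so that $n_i$ is least, with $i=0$ if possible.

**Lemma 4.1.** If all $\nu_{ij}$ and $t_{ijk}$ vanish, then $[X]$ comes from $\Omega_8(B(F,w))$.

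*Proof.* Since $N_3\Omega_6=N_3$ and $N_2\Omega_6\subseteq N_2$, the map $H_2(N_*\Omega_6)\to H_2(N_*)$ is injective. By (4.4), it suffices to show that our numbers detect $H_8(K)/\operatorname{im}H_8(K(F,2))$.

We recall the homology of $K_i=K(C_i,2)$ for finite $C_i$ [Ca]. The groups $H_2$, $H_4$ and $H_6$ come from $\mathbb{CP}^\infty$, and $H_3=0$. For odd $n_i$, the group $H_5$ vanishes and $H_8$ comes from $\mathbb{CP}^\infty$. For even $n_i$, both $H_5$ and the quotient of $H_8$ by the image from $\mathbb{CP}^\infty$ have order two. They are detected by $Sq^2\beta_i$ and $\beta_iSq^2\beta_i$ respectively.

By the Künneth theorem, the remaining summands of the quotient are the groups $\operatorname{Tor}(H_2K_i,H_5K_j)$ and $\operatorname{Tor}(C_i,\operatorname{Tor}(C_j,C_k))$. These are detected by $\nu_{ij}$ and $t_{ijk}$. ∎

The next three lemmas supply manifolds realising these numbers.

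**Lemma 4.2.** For $H=\mathbb Z/2=\langle a\rangle$ and $w=0$, the manifold $X_a=G_2/SO(4)$ has invariant (a), and $\beta Sq^2\beta=x\beta^2=1$.

*Proof.* By [BH, §17], $X_a$ is spin and simply connected, with $H_2=\mathbb Z/2$, $H_3=0$ and $H_4=\mathbb Z$. Its nonzero mod 2 class $x$ of degree two is $w_2(E)$ for an $SO(3)$-bundle $E$. This class satisfies $x^3=(Sq^1x)^2$ and $x^4\ne0$, which gives the last assertion.

Orient $X_a$ so that $\sigma=1$. Positive scalar curvature gives $\hat A=0$, so $p=p_1/2$ has $p^2=1$ and generates $H^4$. Write $p_1(E)=kp$, where $k$ is odd because $x^2\neq0$. The Dirac operator twisted by $E\otimes\mathbb C$ has index $(k^2-k)/12$, so $k\equiv1$ mod 4. Thus $\mathfrak P(x)\equiv p_1(E)\equiv p$ mod 4, and $u_{X_a}=p\otimes(a_*+\alpha(a))$. ∎

**Lemma 4.3.** Let $H$ be an elementary abelian 2-group with basis $e,a$ or $e,a,a'$, and let $w$ be dual to $e$. Denote the classes dual to $a$ and $a'$ by $x$ and $y$. In the first case there is a manifold $X_b$ with invariant (b) and $w_2w_3Sq^1x=1$. In the second there is a manifold $X_c$ with invariant (c) and $w_2Sq^1x\,Sq^1y=1$.

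*Proof.* Here $B=BSO\times K'$, where $K'$ is a product of one or two copies of $K(\mathbb Z/2,2)$. The oriented bordism spectral sequence collapses at 2 [CF]. So the classes $[X]$, $p_1\cap[X]$ and $w_2w_3\cap[X]$ give an isomorphism
$$\tilde\Omega_8^{SO}(K')\cong H_8(K')\oplus H_4(K')\oplus H_3(K';\mathbb Z/2).$$
In the second case
$$u_X=p_1\,\rho(e)+v_4\,(0,2\gamma(e))+w_2x\,(e{\cdot}a)+w_2y\,(e{\cdot}a')+xy\,(a{\cdot}a')+\mathfrak P(x)\,\alpha(a)+\mathfrak P(y)\,\alpha(a'),$$
and in the first case the terms with $y$ are absent. The components of $\mathfrak P(u_X)$ are the Pontryagin squares and pairwise products of these coefficients.

We compute them from $p_1\equiv w_2^2$ mod 2, from $\mathfrak P(w_2)=2v_4-p_1$, and from the Wu relations $Sq^1=0$, $Sq^2=w_2$ and $Sq^4=v_4$ into the top degree. We also use the product formula for mod 2 classes of degree two (see [Th]):
$$\mathfrak P(xy)=\mathfrak P(x)\mathfrak P(y)+2(x+y)\,Sq^1x\,Sq^1y.$$

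For $X_b$, take $[X]=0$, $p_1\cap[X]=0$ and $w_2w_3Sq^1x=1$. The products involving $\mathfrak P(x)$ vanish, as do $\mathfrak P\mathfrak P(x)$ and $v_4w_2x=p_1x^2$. We have
$$p_1w_2x=Sq^2(w_2^2x)=w_3^2x=w_2w_3Sq^1x=1.$$
Since $w_3xSq^1x=w_2(Sq^1x)^2=0$, the product formula gives $\mathfrak P(w_2x)=2$. As $2\gamma(e{\cdot}a)=[e{\cdot}a,e{\cdot}a]$, the invariant is (b).

For $X_c$, work in the summand belonging to the smash product of the two factors of $K'$, and take $p_1\cap[X]=0$. By the Künneth theorem we can choose $[X]$ with
$$x^3y=xy^3=0,\quad\mathfrak P(x)\mathfrak P(y)=0,\quad x(Sq^1y)^2=1,\quad(Sq^1x)^2y=0.$$
Then $w_2xy^2=Sq^2(xy^2)=1$, while $w_2x^2y=0$ and $\mathfrak P(xy)=2$. The other numbers involving both $x$ and $y$ vanish. So the invariant is (c). Finally,
$$w_2Sq^1x\,Sq^1y=Sq^2(Sq^1x\,Sq^1y)=x(Sq^1y)^2+(Sq^1x)^2y=1.\qquad∎$$

**Lemma 4.4.** Let $n\ne2$ be a prime power and let $H=(\mathbb Z/n)^3$, with dual classes $z,x,y$. Suppose that $w=0$, or that $n$ is even and $w=z$ mod 2. Then some class in $\Omega_8(B)$ has $z\,\beta x\,\beta y=\pm1$ and $\chi=0$.

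*Proof.* We first find a closed 5-manifold $Y$ over $B(\mathbb Z/n,w)$, with class $z$, and classes $r,s\in H^1(Y;\mathbb Z/n)$ such that $rs\,\beta z=\pm1$. Let $L$ be a 3-dimensional lens space with fundamental group $\mathbb Z/n$, and let $\ell$ generate $H^1(L;\mathbb Z/n)$, with $\ell\,\beta\ell=\pm1$. If $w=0$, take $Y=L\times S^1\times S^1$, with $r=\ell$, with $z$ the product of $\ell$ and the first circle class, and with $s$ the second circle class.

If $w\ne0$, then $4\mid n$. Use the James spectral sequence for $K(\mathbb Z/n,2)_+\wedge B\mathbb Z/n\wedge B\mathbb Z/n$. Its mod 2 cohomology has basis $rs$ in degree 2, and basis $\bar rs,r\bar s$ in degree 3, where bars denote Bocksteins. We have
$$Sq^2_w(rs)=zrs,\qquad Sq^2_w(\bar rs)=\bar r^2s+z\bar rs,\qquad Sq^2_w(r\bar s)=r\bar s^2+zr\bar s.$$
The first equation gives $E^3_{2,2}=0$. So an integral 5-dimensional class is represented by a manifold as soon as it annihilates the other two expressions.

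By the Künneth theorem there is a class with $rs\,\beta z=\pm1$. Adding classes from $\operatorname{Tor}(H_3,H_1)$ and $\operatorname{Tor}(H_1,H_3)$ of the last two factors adjusts $\bar r^2s$ and $r\bar s^2$ arbitrarily. It does not affect the numbers involving $z$. This produces $Y$.

On $X=L\times Y$ put $x=\ell r$ and $y=\ell s$. Then $z\,\beta x\,\beta y=\pm1$. Consider the class
$$(X;z,x,y)-(X;z,x,0)-(X;z,0,y)+(X;z,0,0).$$
It has the same value of $z\,\beta x\,\beta y$, and it has signature zero. The components of $u_X$ are $u_Y$, $zx$, $zy$, $xy$, $\mathfrak P(x)$ and $\mathfrak P(y)$. Only those components of $\mathfrak P(u_X)$ that involve both $x$ and $y$ survive in the alternating sum.

The square of a degree one class is zero for odd $n$, and is $n/2$ times its Bockstein for even $n$. Since $n\ne2$, we get $x^2=y^2=0$ mod $n$. Also $\ell^2$ is pulled back along a map $L\to S^2$, so $xy$ is pulled back from the 7-manifold $S^2\times Y$. Hence $u_Y\cdot xy$, $z^2xy$ and $\mathfrak P(xy)$ vanish.

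The product $\mathfrak P(x)\mathfrak P(y)$ vanishes too. For odd $n$ both factors are zero, and for even $n$ both lift to the coefficient group $n\mathbb Z/2n\mathbb Z$. Every remaining component is a mod $n$ product containing $x^2$ or $y^2$. ∎

*Proof of Theorem 1.3(2).* By Lemmas 4.2 and 4.3 and naturality, the listed elements belong to $\mathcal C(H,w)$. Conversely, let $X$ be given. By Lemma 4.1, it suffices to make all its numbers $t_{ijk}$ and $\nu_{ij}$ vanish by subtracting images of the classes in Lemmas 4.2–4.4.

Consider $t_{ijk}$. The $n_i$-torsion subgroup of $C_i\oplus C_j\oplus C_k$ is $(\mathbb Z/n_i)^3$. On it, $w$ is either zero or the first coordinate mod 2. Its inclusion in $H$ preserves the Bocksteins. We realise $t_{ijk}=\pm1$ over this subgroup as follows:

- if $n_i\ne2$, use Lemma 4.4;
- if $n_i=2$ and $w$ vanishes on the subgroup, use $X_a$ with $a$ the sum of the three generators;
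- otherwise, use $X_c$.

This does not affect the other triples. We may therefore assume that all $t_{ijk}$ vanish.

The Wu relation for $\beta_i\beta_j$ gives $\nu_{ij}+\nu_{ji}=w_2\beta_i\beta_j$. If $w=0$, then $\nu$ is symmetric. If $w\ne0$, then $w_2=x_0$ mod 2. For distinct $0,i,j$, the component of $[X]$ in $H_8(K_0\wedge K_i\wedge K_j)$ now comes from $F$, so $x_0\beta_i\beta_j=0$ and $\nu_{ij}=\nu_{ji}$. It remains to consider $j=0$ when $w\neq0$ and $C_0$ is finite.

If $4\mid n_0$, then $2x_0\beta_0\beta_i$ is the Bockstein of $x_0^2\beta_i$, so it vanishes mod $n_0$. Thus $x_0\beta_0\beta_i$ is even, and $\nu$ is symmetric.

If $n_0=2$, then for all $i$
$$\nu_{0i}=w_3Sq^2\beta_i=w_2\beta_i^2=Sq^2(\beta_i^2)=0,\qquad\nu_{i0}=w_2w_3\beta_i.$$
Subtracting images of $X_b$ makes every $\nu_{i0}$ zero.

In every case we are left with a symmetric matrix $\nu$, supported on those $i$ for which the element $a_i\in C_i$ of order two has $w(a_i)=0$. The images of $X_a$ with $a=a_i$ and $a=a_i+a_j$ span all such matrices. The manifolds used in these last steps involve at most two summands, so they leave the $t_{ijk}$ equal to zero. ∎

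## 5. Examples

### 5.1. 2-connected manifolds

If $H=0$, then $A=\mathbb Za_*$ and $u=p_1(M)/2$. The group $\mathcal K_1$ is $\operatorname{Hom}(TG,\mathbb Z/2)$, which measures the difference between two quadratic linking families.

The groups $\mathcal L$ and $\mathcal C$ consist of the pairs $(\sigma,p^2)$ with $p^2\equiv\sigma$ modulo 8 and modulo 224 respectively. Let $d$ be the divisibility of $u$ modulo torsion, which is even. The values of $\iota$ are the integers $2dk-d^2l$ with $k\equiv l$ mod 2, and these generate $2\operatorname{lcm}(4,d)\mathbb Z$. Thus $\mathcal K_2$ is cyclic of order $\gcd(28,\operatorname{lcm}(4,d)/4)$. This is the group in which two generalised Eells–Kuiper invariants differ in [CN].

### 5.2. Rational homology spheres

*Proof of Corollary 1.5.* We first show that $\Omega(\mathbb Z/n,0)=0$. A cycle in Theorem 1.2 has the form $m=3k_0z^2s+3k_1zs^2+k_2s^3$, with $3k_0+3nk_1+n^2k_2=0$. The congruence mod 48 says that $6\mid k_2$ and that $k_0+k_1$ is even. In particular, $k_1$ is even if $n$ is even. The boundaries of $6zst$, $3s^2t$ and $3st^2$ have $(k_1,k_2)=(-2,0)$, $(0,-3)$ and $(n,-3)$. Hence $m$ is a boundary.

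So there is only one base, and it has $\omega=0$ and $G=0$. Its obstruction groups are $\mathcal K_1=0$ and $\mathcal K_2=\mathcal L/\mathcal C$. Write elements of $\mathbb Z\oplus\Gamma(A)$ as $(\sigma,p^2,y_1,y_2)$, with $y_1=pz^2\in\Gamma(H)$ and $y_2=z^4\in\Gamma(\Gamma(H))$.

For the free cover $\mathbb Z$, the group $\mathcal L$ is defined by $p^2\equiv\sigma$ mod 8 and $y_1\equiv y_2$ mod 2. By (1.2), the group $\mathcal C$ is defined by $p^2\equiv\sigma$ mod 224, $y_1\equiv y_2$ mod 24 and $y_2\equiv0$ mod 2. The quotient is $\mathbb Z/28\oplus\mathbb Z/12\oplus\mathbb Z/2$, with coordinates
$$\bigl((p^2-\sigma)/8,\ (y_2-y_1)/2,\ y_2\bigr).$$

For odd $n$, both $y_i$ are taken mod $n$, and the last two summands become $\mathbb Z/\gcd(n,12)$. For even $n$, they are taken mod $2n$ and mod $4n$, which leaves $\mathbb Z/\gcd(n,12)\oplus\mathbb Z/2$. We must then divide by the element (a), which has $(y_1,y_2)=(n^2/4,n^4/16)$. This element is zero if $8\mid n$ and has order two otherwise. In all cases $|\mathcal K_2|=28\gcd(n,24)$.

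It remains to forget the marking. Each $M$ has a null-bordism $W$ with $W\to B$ 4-connected. The group $H_4(W)$ is free and carries a nonsingular characteristic form. By Mayer–Vietoris, its class in $\mathcal L/\mathcal C$ depends only on the marked manifold, and $\delta_2$ is the difference of two such classes.

An automorphism of $H$ is multiplication by an integer $k$, which we may take prime to 6. It multiplies $y_1$ by $k^2$ and $y_2$ by $k^4$. Since $k^2\equiv1$ mod 24, it acts trivially on $\mathcal L/\mathcal C$. ∎

**Remark 5.1.** For $n=3$, the invariant beyond that of Eells and Kuiper is $2z^4-p_1z^2\in\mathbb Z/3$, evaluated on a coboundary over which $z\in H^2(M;\mathbb Z/3)$ extends. It is well defined because on a closed oriented 8-manifold
$$2z^4=\mathcal P^1(z^2)=p_1z^2\bmod3.$$
Adding a hyperbolic plane with $\mu=\alpha(1)$ on both basis vectors changes it by 1, and leaves the Eells–Kuiper invariant unchanged.

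## References

[BH] A. Borel and F. Hirzebruch, *Characteristic classes and homogeneous spaces I*, Amer. J. Math. 80 (1958).

[Ca] H. Cartan, *Algèbres d'Eilenberg–Mac Lane et homotopie*, Séminaire Henri Cartan 7 (1954/55).

[CF] P. Conner and E. Floyd, *Differentiable periodic maps*, Springer, 1964.

[Cr] D. Crowley, *The classification of highly connected manifolds in dimensions 7 and 15*, PhD thesis, Indiana University, 2002.

[CNa] D. Crowley and Cs. Nagy, *The Witt groups of extended quadratic forms over $\mathbb Z$*, arXiv:2404.09189.

[CN] D. Crowley and J. Nordström, *The classification of 2-connected 7-manifolds*, arXiv:1406.2226.

[DP] A. Dold and D. Puppe, *Homologie nicht-additiver Funktoren. Anwendungen*, Ann. Inst. Fourier 11 (1961).

[J] P. Jupp, *Classification of certain 6-manifolds*, Proc. Cambridge Philos. Soc. 73 (1973).

[KM] M. Kervaire and J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963).

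[K1] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[K2] M. Kreck, *On the classification of 1-connected 7-manifolds with torsion free second homology*, arXiv:1805.02391.

[KS] M. Kreck and S. Stolz, *Some nondiffeomorphic homeomorphic homogeneous 7-manifolds with positive sectional curvature*, J. Differential Geom. 33 (1991).

[N] Cs. Nagy, *Extended surgery theory for simply-connected $4k$-manifolds*, arXiv:2402.13394.

[Te] P. Teichner, *On the signature of four-manifolds with universal covering spin*, Math. Ann. 295 (1993).

[Th] E. Thomas, *The generalized Pontrjagin cohomology operations and rings with divided powers*, Mem. Amer. Math. Soc. 27 (1957).

[W1] C. T. C. Wall, *Quadratic forms on finite groups, and related topics*, Topology 2 (1963).

[W2] C. T. C. Wall, *Classification problems in differential topology V*, Invent. Math. 1 (1966).

[W3] C. T. C. Wall, *Surgery on compact manifolds*, Academic Press, 1970.

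[W4] C. T. C. Wall, *Quadratic forms on finite groups II*, Bull. London Math. Soc. 4 (1972).

[Wh] J. H. C. Whitehead, *A certain exact sequence*, Ann. of Math. 52 (1950).

[X] F. Xu, *On the simplest simply connected rational homology 7-spheres that are not 2-connected*, arXiv:2603.18661.

[Z] A. Zhubr, *Closed simply connected 6-manifolds: proofs of classification theorems*, Algebra i Analiz 12 (2000).
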